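\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumerate}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
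\newtheorem{cov}[thm]{Convention}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{On the factorization of flips and flops in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that flips and flops of any dimension $n$ are compositions of divisorial contractions and their inverses, once one allows $\Q$-factorial $\ep$-lc singularities for a number $\ep>0$ which depends only on $n$.
\end{abstract}
\maketitle

\section{Introduction}
The minimal model program proceeds by divisorial contractions and flips, and its minimal models are joined by flops \cite{ka}. Divisorial contractions are the simplest of these maps, since each is determined by its target and a single valuation. It is natural to ask whether the other two kinds can be expressed through them, as the Atiyah flop is expressed by one blow-up and one blow-down.

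For terminal threefolds the answer is yes. J. A. Chen and Hacon \cite{ch} reduced flips to divisorial contractions and flops. J. A. Chen \cite{jc}, building on work of Hayakawa \cite{ha}, resolved every terminal threefold singularity by divisorial contractions. H.-K. Chen \cite{hk} decomposed terminal flops into divisorial contractions to points, blow-ups of smooth curves and their inverses. These results rest on the classification of terminal singularities, which is not available in dimension four or more.

General theorems do not fill this gap. Weak factorization \cite{akmw,wl} applies only to smooth varieties. The intermediate varieties of a Hironaka resolution need not be $\Q$-factorial or klt, and the minimal model program which leads from a resolution back to the given variety contains flips in general.

In this paper we answer the question in every dimension for $\ep$-lc varieties with $\ep$ small. These form a class which contains the terminal varieties and is preserved by the minimal model program. By a \emph{divisorial contraction} we mean a birational morphism of $\Q$-factorial projective varieties whose exceptional locus is a prime divisor.

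\begin{thm}\label{mthm}
For every $n$ there is a number $\ep(n)>0$ with the following property. Let $0<\ep\leq\ep(n)$ and let $X\dashrightarrow X'$ be a birational map between $\Q$-factorial $\ep$-lc complex projective varieties of dimension $n$. Then this map is a composition
\[X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m=X'\]
in which every $X_i$ is projective, $\Q$-factorial and $\ep$-lc, and every step is a divisorial contraction or the inverse of one. If $X\dashrightarrow X'$ is a map over a variety $S$, then so are all the steps.
\end{thm}

\begin{cor}
Every flip and every flop of $\Q$-factorial terminal projective $n$-folds is a composition of divisorial contractions between $\Q$-factorial $\ep(n)$-lc varieties and their inverses.
\end{cor}

Theorem \ref{mthm} follows from weak factorization and the next theorem, which is a higher-dimensional counterpart of the resolution in \cite{jc}.

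\begin{thm}\label{rthm}
Let $0<\ep\leq\ep(n)$ and let $X$ be a $\Q$-factorial $\ep$-lc projective variety of dimension $n$. There is a sequence of divisorial contractions
\[X_m\rightarrow X_{m-1}\rightarrow\cdots\rightarrow X_0=X\]
such that $X_m$ is smooth and every $X_i$ is $\Q$-factorial and $\ep$-lc.
\end{thm}

The constant $\ep(n)$ comes from an ascending chain condition, and we do not compute it. When $X$ is terminal we do not prove that all the $X_i$ can be chosen terminal. Accordingly, some of our steps are log extremal contractions which are not $K$-negative. Inside the terminal category we prove the following weaker statement.

\begin{thm}\label{tthm}
Let $X$ be a $\Q$-factorial terminal projective variety of any dimension and let $X\dashrightarrow Z$ be a rational map to a projective variety. There is a sequence $X_m\rightarrow\cdots\rightarrow X_0=X$ of $K$-negative divisorial contractions between terminal varieties such that $X_m\dashrightarrow Z$ is a morphism.
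\end{thm}

We explain the proofs. For Theorem \ref{tthm} we repeatedly extract a divisor which computes the canonical threshold of a linear system. The log canonical threshold never decreases in this process, and the ascending chain condition \cite{hmx} makes it stop. This mechanism comes from Corti's treatment of the Sarkisov program \cite{co}; see also \cite{he}.

A linear system does not detect the singularities which the extractions themselves create. For Theorem \ref{rthm} we replace it by the canonical class of a foliation. We fix a flag $\F_1\subset\cdots\subset\F_n$ of algebraically integrable foliations and make them log canonical one after another. The existence and the termination of the extractions rely on two recent theorems about foliations, due to Cascini, Han, Liu, Meng, Spicer, Svaldi and Xie \cite{c25} and to Cascini, Liu, Spicer and Svaldi \cite{clss}. We show that after the $r$-th round there are $r$ logarithmic coordinates with regular dual vector fields near every point, and that these survive all later extractions. After $n$ rounds only abelian quotient singularities remain, and they are resolved by weighted blow-ups. The flag plays the role of the fibrations by curves in \cite{adj}, and the local argument extends the characterization of log canonical vector fields in \cite{mp}.

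Section \ref{spre} contains notation and the results we quote. In Section \ref{smax} we prove a termination lemma and Theorem \ref{tthm}. A single round is constructed in Section \ref{sfol}, and its local effect is determined in Section \ref{sfr}. Theorems \ref{rthm} and \ref{mthm} are proved in Section \ref{sfac}.

\section{Preliminaries}\label{spre}
\subsection{Conventions}
Varieties are normal and defined over $\Cc$. For a prime divisor $E$ over $X$ we write $v_E$ for its valuation, $\Oo_E$ for the valuation ring and $A(E,X)$ for its log discrepancy. The variety $X$ is \emph{$\ep$-lc} if $A(E,X)\geq\ep$ for all $E$. Other terminology follows \cite{km}.

A birational morphism to a $\Q$-factorial variety has exceptional locus of pure codimension one. So a birational morphism $Y\rightarrow X$ of $\Q$-factorial projective varieties which contracts exactly one divisor $E$ is a divisorial contraction. We say that it \emph{extracts} $E$. For every $F$ we then have
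\begin{equation}\label{eA}
A(F,Y)=A(F,X)-\big(A(E,X)-1\big)v_F(E).
\end{equation}

\subsection{Logarithmic orders and local covers}\label{scov}
Let $T_E$ be the module of derivations $\xi$ of $\Cc(X)$ with $v_E(\xi g)\geq v_E(g)$ for all $g$. These are the vector fields which are regular and tangent to $E$ at its generic point. For a rational polyvector field or differential form, $\ord_E$ denotes its order with respect to the lattice $\bigwedge^kT_E$ or $\bigwedge^kT_E^\vee$. Every form $dg/g$ has $\ord_E\geq0$. If $\Omega$ is a rational top form and $K_X=\dv\Omega$, then
\[A(E,X)=\ord_E\Omega-v_E(K_X).\]
If $\tilde E$ lies over $E$ in a finite extension of $\Cc(X)$, then $T_{\tilde E}=\Oo_{\tilde E}\otimes T_E$. Hence all orders are multiplied by the ramification index.

Let $X$ be $\Q$-factorial and klt, and fix finitely many prime divisors through a closed point $x$. They generate a finite subgroup of the local class group. Write it as a sum of cyclic groups and take the corresponding index one covers. Over a small affine neighbourhood $V$ of $x$ we obtain an abelian Galois cover $\pi:\Spec R\rightarrow V$. It is \'etale in codimension one and has a single point $\tilde x$ over $x$. The pull-back of each of the given divisors is the divisor of an eigenfunction of the Galois group. We call $\pi$ a \emph{local cover} for these divisors. The variety $\Spec R$ is klt by \cite[Proposition 5.20]{km}.

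\subsection{Adjoint foliated structures}
An \emph{algebraically integrable foliation} $\F$ is the space of all derivations of $\Cc(X)$ which kill a given subfield. We also regard it as a saturated subsheaf of the tangent sheaf of any birational model. Put $\iota(E)=0$ if $E$ is $\F$-invariant and $\iota(E)=1$ otherwise. If $\Xi$ generates the top exterior power of $\F$ over $\Cc(X)$, then on any model
\begin{equation}\label{eKF}
K_\F=-\sum_P\big(\ord_P\Xi+\iota(P)\big)P.
\end{equation}

Let $X$ be $\Q$-factorial, $B\geq0$ and $0\leq t\leq1$. Write $a(E)$ for the discrepancy of $E$ with respect to $tK_\F+(1-t)K_X+B$. The structure $(X,\F,B,t)$ is \emph{lc} if $a(E)\geq-t\iota(E)-(1-t)$ for all $E$, and \emph{klt} if all these inequalities are strict.

\begin{thm}[{\cite[Theorem 2.2.3]{c25}, \cite[Proposition 3.3]{c24}}]\label{ext}
Let $X$ be $\Q$-factorial and klt, let $\F$ be algebraically integrable, and let $(X,\F,B,t)$ be klt with $t<1$. Let $E$ be exceptional over $X$ with $a(E)\leq0$. Then there is a projective birational morphism $Y\rightarrow X$ with $Y$ $\Q$-factorial whose only exceptional divisor is $E$. Moreover $Y$ is klt.
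\end{thm}

The first reference gives $Y$. The crepant structure on $Y$ is klt, and the second reference then shows that $Y$ is klt. The case $t=0$ is \cite[Corollary 1.4.3]{bchm}.

\begin{thm}[{ACC for interpolated lc thresholds, \cite{clss}}]\label{acc}
Fix $d$. The numbers
\[\lct(X;\F)=\sup\{t\in[0,1]\mid(X,\F,0,t)\text{ is lc}\},\]
where $X$ is a klt variety of dimension $d$ and $\F$ is an algebraically integrable foliation with $K_\F$ $\Q$-Cartier, satisfy the ascending chain condition.
\end{thm}

\begin{defn}
We define $\ep(n)$ by requiring that $1-\ep(n)$ be the largest number smaller than one in the set of Theorem \ref{acc} for $d=n+1$.
\end{defn}

\section{Maximal extractions}\label{smax}
\subsection{A termination lemma}
\begin{defn}
Let $X$ be klt. A $\Q$-valued function $\ell(\cdot,X)$ on the prime divisors over $X$ is \emph{admissible} if it is non-negative on the divisors of $X$ and the following holds. There are a resolution $W\rightarrow X$ and a simple normal crossing divisor $\Sigma=\sum\Sigma_j$ on $W$ such that $W\setminus\Sigma\rightarrow X$ is an open immersion and
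\begin{equation}\label{ectl}
\ell(F,X)\geq\sum_j\ell(\Sigma_j,X)\,v_F(\Sigma_j)\quad\text{for all }F.
\end{equation}
For $c\geq0$ we put
\[A_c(F,X)=A(F,X)+c\,\ell(F,X),\qquad\lambda(X)=\sup\{c\mid A_c(F,X)\geq0\text{ for all }F\}.\]
\end{defn}

From (\ref{ectl}) we get
\begin{equation}\label{ekey}
A_c(F,X)\geq A(F,W,\Sigma)+\sum_jA_c(\Sigma_j,X)\,v_F(\Sigma_j),
\end{equation}
where the log discrepancy $A(F,W,\Sigma)$ is a non-negative integer. Note that $\lambda(X)>0$, and that $\lambda(X)=\infty$ exactly when $\ell(\cdot,X)\geq0$.

\begin{lem}\label{fin}
Let $\ell$ be admissible and write $\lambda=\lambda(X)$.
\begin{enumerate}[(1)]
\item If $c<\lambda$, then $A_c(\cdot,X)>0$, and only finitely many exceptional divisors $F$ satisfy $A_c(F,X)\leq1$.
\item If $\lambda<\infty$, then divisors with $A_\lambda(F,X)=0$ exist, and they have finitely many centers on $X$.
\item Assume that $\lambda<\infty$ and $A_b(\cdot,X)\geq1$ for some $b\geq0$. Then there are $c\in[b,\lambda)$ and an exceptional divisor $E$ such that
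\begin{equation}\label{emax}
A_c(\cdot,X)\geq1,\qquad A_c(E,X)=1,\qquad\ell(E,X)<0.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
The function $A_c$ is affine in $c$ and positive at $c=0$, so it is positive for $c<\lambda$. Let $F$ be exceptional with $A_c(F,X)\leq1$. Its center on $W$ lies in $\Sigma$, since otherwise $A(F,W,\Sigma)\geq2$. So the sum in (\ref{ekey}) is positive and $A(F,W,\Sigma)=0$. Thus $F$ is monomial with respect to $\Sigma$, and (\ref{ekey}) bounds its weights. This proves (1).

By (\ref{ekey}), a finite $\lambda$ is computed by some $\Sigma_j$, and any $F$ with $A_\lambda(F,X)=0$ is centered at a stratum of $\Sigma$. This proves (2).

For (3), let $c$ be the infimum of $(A(F,X)-1)/|\ell(F,X)|$ over all $F$ with $\ell(F,X)<0$. Then $b\leq c<\lambda$, and the infimum is attained by (1). If $\ell(F,X)\geq0$, then $A_c(F,X)\geq A_b(F,X)\geq1$.
\end{proof}

We call a divisorial contraction a \emph{maximal extraction} if its exceptional divisor satisfies (\ref{emax}) for some $c\geq0$.

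\begin{lem}\label{term}
Let $X_0\leftarrow X_1\leftarrow\cdots$ be an infinite sequence of maximal extractions, with respect to admissible functions $\ell(\cdot,X_i)$. Let $E_i$ be the divisor extracted from $X_i$, and assume that
\begin{equation}\label{el}
\ell(F,X_{i+1})=\ell(F,X_i)-\ell(E_i,X_i)\,v_F(E_i)\quad\text{for all }F.
\end{equation}
Then the numbers $\lambda(X_i)$ are finite, non-decreasing and not eventually constant.
\end{lem}
\begin{proof}
Let $c_i$ be the number in (\ref{emax}) for $E_i$. Then $c_i<\lambda(X_i)<\infty$. By (\ref{eA}) and (\ref{el}),
\begin{equation}\label{emon}
A_c(F,X_{i+1})=A_c(F,X_i)+(c-c_i)\,|\ell(E_i,X_i)|\,v_F(E_i).
\end{equation}
Taking $c=\lambda(X_i)$ gives $\lambda(X_{i+1})\geq\lambda(X_i)$.

Suppose that, after renumbering, $\lambda(X_i)=\lambda$ for all $i$. By (\ref{emon}), we have $A_\lambda(F,X_i)=0$ if and only if $A_\lambda(F,X_0)=0$ and $v_F(E_j)=0$ for all $j<i$. The last condition says that $X_i\rightarrow X_0$ is an isomorphism over the generic point of the center of $F$. By Lemma \ref{fin}(2), for each $i$ one of finitely many centers has this property. Hence one divisor $G$ satisfies $A_\lambda(G,X_0)=0$ and $v_G(E_i)=0$ for all $i$. It follows that
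\[1\leq A_{c_i}(G,X_i)=A(G,X_0)(1-c_i/\lambda).\]
So there is $c'<\lambda$ with $c_i\leq c'$ for all $i$. Now (\ref{emon}) gives $A_{c'}(E_i,X_0)\leq A_{c'}(E_i,X_i)\leq1$ for all $i$. The $E_i$ are distinct, which contradicts Lemma \ref{fin}(1).
\end{proof}

\subsection{Eliminating indeterminacy}
\begin{proof}[Proof of Theorem \ref{tthm}]
Let $\Hh$ be a linear system without fixed components which defines the map. For a $\Q$-factorial terminal variety $Y$ with a projective birational morphism to $X$, let $\Hh_Y$ be its proper transform and put
\[\ell(F,Y)=-\min\{v_F(H)\mid H\in\Hh_Y\}.\]
A log resolution of $\Hh_Y$ shows that $\ell$ is admissible, and (\ref{el}) holds.

Assume that $\Hh_Y$ has a base point, and let $H_0,H_1,\ldots$ be general members. At most $n=\dim Y$ $\Q$-Cartier components of coefficient one of an lc pair can pass through a point \cite[Theorem 18.22]{k92}. Hence $\lct(Y;H_0+\cdots+H_n)<1$. On a log resolution one then sees that
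\[\lambda(Y)=(n+1)\lct(Y;H_0+\cdots+H_n).\]
These numbers satisfy the ascending chain condition by \cite[Theorem 1.1]{hmx}.

We construct a terminal maximal extraction as in \cite{co}. Take $c$ from Lemma \ref{fin}(3) with $b=0$. It is positive because $Y$ is terminal. For $k>2c$ the pair $(Y,\frac ck(H_1+\cdots+H_k))$ is klt and canonical, and its crepant exceptional divisors are those with $A_c(F,Y)=1$. By \cite[Corollary 1.4.3]{bchm} there is a $\Q$-factorial terminal variety $Y'\rightarrow Y$ which extracts exactly these divisors. Run a $K_{Y'}$-MMP with scaling over $Y$. It ends with $Y$, because $Y$ is $\Q$-factorial and terminal. Its last step is a $K$-negative divisorial contraction from a terminal variety, and this is a maximal extraction.

Start with $Y=X$ and repeat this construction as long as there is a base point. By Lemma \ref{term} the process stops.
\end{proof}

\section{Resolving a foliation}\label{sfol}
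\subsection{The flag}
\begin{cov}\label{flag}
Let $X$ be a $\Q$-factorial klt projective $n$-fold. Choose a smooth open set $U\subset X$ whose complement is a divisor, and an \'etale morphism $(f_1,\ldots,f_n):U\rightarrow\Gm^n$. Put $\delta_i=f_i\,\partial/\partial f_i$ and
\[\F_r=\langle\delta_1,\ldots,\delta_r\rangle,\qquad\Xi_r=\delta_1\wedge\cdots\wedge\delta_r.\]
A \emph{model} is a $\Q$-factorial klt projective variety $Y$ with a birational morphism to $X$ which is an isomorphism over $U$. We write $D$ for the reduced divisor $Y\setminus U$, and we put
\[L_r=-\sum_{P\subset D}(\ord_P\Xi_r)P,\qquad\ell_r(F,Y)=-\ord_F\Xi_r-v_F(L_r).\]
In this section $r$ is fixed, and $A_c$ and $\lambda$ refer to $\ell_r$.
\end{cov}

Let $D^h$ be the sum of the components of $D$ which are not $\F_r$-invariant. By (\ref{eKF}) we have $L_r=K_{\F_r}+D^h$, and $\ell_r(F,Y)-\iota(F)$ is the discrepancy of $F$ with respect to $K_{\F_r}+D^h$. Formula (\ref{el}) holds for every divisorial contraction between models.

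The form $\bigwedge_{i\leq r}df_i/f_i$ takes the value one on $\Xi_r$, so $\ord_F\Xi_r\leq0$ for all $F$. If $F$ is exceptional and its center meets $U$, we get $\ell_r(F,Y)\geq0$ and $A_c(F,Y)\geq2$. Therefore exceptional divisors with $A_c\leq1$ are centered in $D$.

\begin{lem}\label{adm}
The function $\ell_r(\cdot,Y)$ is admissible, with a divisor $\Sigma$ which contains the preimage of $D$.
\end{lem}
\begin{proof}
Resolve the indeterminacy of $(f_{r+1},\ldots,f_n)$ and apply weak toroidalization (\cite[Theorem 2.1]{ak}, \cite[Theorem 1.1]{adk}). We obtain a resolution $W\rightarrow Y$ and a simple normal crossing divisor $\Sigma$ such that $W\setminus\Sigma$ is an open subset of $U$ and $\F_r$ is induced by a toroidal morphism from $(W,\Sigma)$. So $\F_r\cap T_W(-\log\Sigma)$ is a subbundle of $T_W(-\log\Sigma)$.

Let $g\Xi_r$ be a local generator of its determinant at the center of $F$. Some logarithmic $r$-form takes the value one on it, hence $\ord_F(g\Xi_r)\leq0$. Since $\dv g=-\sum(\ord_{\Sigma_j}\Xi_r)\Sigma_j$ locally, we obtain
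\[\ell_r(F,Y)\geq v_F(g)-v_F(L_r)=\sum_j\ell_r(\Sigma_j,Y)\,v_F(\Sigma_j).\]
Finally, $\ell_r(\cdot,Y)$ vanishes on the components of $D$ and is non-negative on the other divisors of $Y$.
\end{proof}

\begin{lem}\label{bound}
We have $\ell_r(F,Y)\leq A(F,Y)$ for all $F$.
\end{lem}
\begin{proof}
Let $\Omega=\bigwedge_{i\leq n}df_i/f_i$ and $K_Y=\dv\Omega$. Contracting $\Omega$ with $\Xi_r$ gives $\omega=\bigwedge_{i>r}df_i/f_i$, so $\ord_F\omega=\ord_F\Omega+\ord_F\Xi_r$. Put $N=K_Y-L_r=\sum_{P\subset D}(\ord_P\omega-1)P$. Then
\[A(F,Y)-\ell_r(F,Y)=\ord_F\omega-v_F(N).\]
Take a local cover for the components of $D$ at a point of the center of $F$, and write $\pi^*N=\dv g$. The form $\omega/g$ is regular in codimension one on the cover, which is klt. It is therefore regular on every resolution of the cover \cite[Theorem 1.4]{gkkp}. In particular its order along a divisor over $F$ is non-negative.
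\end{proof}

\begin{lem}\label{gap}
If $\lambda(Y)<\infty$, then $\lambda(Y)/(1+\lambda(Y))$ belongs to the set of Theorem \ref{acc} for $d=n+1$. In particular $1/(1+\lambda(Y))\geq\ep(n)$.
\end{lem}
\begin{proof}
We remove the boundary by adding a variable. Choose an affine open set $V\subset Y$ which meets the center of a divisor computing $\lambda(Y)$, and on which $\dv g$ is a positive multiple of $D$ for some function $g$. Let $V'=V\times\Gm$ with coordinate $w$ on $\Gm$. The derivations killing $f_{r+1},\ldots,f_n$ and $gw$ form a foliation $\F'$. It is spanned by the image of $\F_r$ under
\[\xi\longmapsto\xi-\frac{\xi g}{g}\,w\frac{\partial}{\partial w}.\]

Take $(W,\Sigma)$ from Lemma \ref{adm}, restricted over $V$. The map above embeds the pull-back of $T_W(-\log\Sigma)$ as a subbundle of the logarithmic tangent bundle of $(W\times\Gm,\Sigma\times\Gm)$. Hence $\F'$ defines a subbundle there, and the image of $\Xi_r$ has order $\ord_{\Sigma_j}\Xi_r$ along $\Sigma_j\times\Gm$. The divisor $D\times\Gm$ is $\F'$-invariant, so $K_{\F'}$ is the pull-back of $L_r$ by (\ref{eKF}).

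The proof of Lemma \ref{adm} now applies to $\F'$. It shows that log canonicity of $(V',\F',0,t)$ can be tested on the divisors $\Sigma_j\times\Gm$. For them the condition reads $(1-t)A(\Sigma_j,Y)+t\,\ell_r(\Sigma_j,Y)\geq0$. Thus $\lct(V';\F')=\lambda(Y)/(1+\lambda(Y))$.
\end{proof}

\subsection{Lifting vector fields}
\begin{lem}\label{lift}
Let $0\leq c<\lambda(Y)$ and let $E$ be exceptional over $Y$ with $A_c(E,Y)\leq1$.
\begin{enumerate}[(1)]
\item There is a divisorial contraction of models $Y'\rightarrow Y$ which extracts $E$.
\item Let $\xi\in\F_r$ be regular and tangent to $D$ on an open set $V\subset Y$. Then $\xi$ is regular and tangent to $Y'\setminus U$ on the preimage of $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $t=c/(1+c)$. The discrepancies of $(Y,\F_r,tD^h,t)$ are
\[a(F)=(1-t)\big(A_c(F,Y)-1\big)-t\iota(F).\]
So this structure is klt and $a(E)\leq0$. Since $E$ is centered in $D$, Theorem \ref{ext} gives (1).

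For (2) we may assume that the center of $E$ meets $V$. As $Y'$ is normal, it suffices to prove $\xi\in T_E$. Let $p\in E\subset Y'$ be a general point and $y\in V$ its image. The field $\xi$ has a local holomorphic flow $\phi_s$ \cite{kaup}, and $\Phi(y',s)=(\phi_s(y'),s)$ is an automorphism of the germ of $Y\times\Cc$ at $(y,0)$. It preserves $D\times\Cc$. It also preserves $\F_r$, viewed as a foliation of rank $r$ on $Y\times\Cc$, because $\xi$ is tangent to $\F_r$. Hence, for divisible $k$, it multiplies local generators of the $k$-th reflexive powers of the canonical sheaf and of $\det\F_r(-\log D)$ by units. The numbers $kA$ and $-k\ell_r$ are the orders of these generators.

The map $\Phi$ induces a meromorphic map $q$ from a neighbourhood of $(p,0)$ in $Y'\times\Cc$ to $W\times\Cc$. It is holomorphic at a general point of $E'=E\times\Cc$. The proof of Lemma \ref{adm}, and with it (\ref{ekey}), is a local computation with the generators above. Applied to $q$, it gives
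\[1\geq A_c(E,Y)\geq e+\sum_jA_c(\Sigma_j,Y)\mult_{E'}q^*(\Sigma_j\times\Cc),\]
where the integer $e\geq0$ is the order of vanishing along $E'$ of the logarithmic Jacobian of $q$. The sum is positive because $q(E')$ lies over $D$. Therefore $e=0$, and $q$ identifies the logarithmic tangent bundles at a general point of $E'$. The field $\partial/\partial s$ on $W\times\Cc$ corresponds under $q$ to $\partial/\partial s-\xi$. So the latter is regular and tangent to $E'$, which means that $\xi\in T_E$.
\end{proof}

\begin{defn}
An \emph{$r$-frame} on an open subset $V$ of a model consists of non-zero rational functions $y_1,\ldots,y_r$ and vector fields $\xi_1,\ldots,\xi_r\in\F_r$ such that
\begin{enumerate}[(F1)]
\item each $\xi_a$ is regular and tangent to $D$ on $V$;
\item $\xi_ay_a=y_a$, and $\xi_ay_b=0$ for $a\neq b$;
\item $\xi_a$ vanishes along every component of $\dv y_a$ which meets $U\cap V$.
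\end{enumerate}
A model is \emph{$r$-framed} if it is covered by Zariski open sets with $r$-frames. Every model is $0$-framed.
\end{defn}

Conditions (F2) and (F3) are not affected by a modification outside $U$, and (F1) is controlled by Lemma \ref{lift}.

\begin{pro}\label{terminal}
Let $Y$ be an $r$-framed $\ep$-lc model. There is a sequence of divisorial contractions of $\ep$-lc models $Y_k\rightarrow\cdots\rightarrow Y_0=Y$ such that $Y_k$ is terminal and $r$-framed.
\end{pro}
\begin{proof}
Extract an exceptional divisor with $A(E,Y)\leq1$, using Lemma \ref{lift} for $\F_n$ and $c=0$. Frames pull back to frames. By (\ref{eA}) no log discrepancy decreases. So the finite number of exceptional divisors with $A\leq1$ drops, and we conclude by induction.
\end{proof}

\begin{pro}\label{round}
Let $Y$ be a terminal $(r-1)$-framed model. There is a sequence of divisorial contractions of $\ep(n)$-lc models $Y_k\rightarrow\cdots\rightarrow Y_0=Y$ such that $Y_k$ is $(r-1)$-framed and $\ell_r(\cdot,Y_k)\geq0$.
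\end{pro}
\begin{proof}
Suppose that $Y_i$ is $(r-1)$-framed and $A_b(\cdot,Y_i)\geq1$ for some $b\geq0$. For $i=0$ we can take $b=0$. If $\lambda(Y_i)=\infty$, we stop. Otherwise take $c$ and $E$ from Lemma \ref{fin}(3), and let $Y_{i+1}\rightarrow Y_i$ be the extraction of $E$ given by Lemma \ref{lift}. Since $\F_{r-1}\subset\F_r$, the model $Y_{i+1}$ is $(r-1)$-framed. By (\ref{emon}) and Lemma \ref{bound},
\[1\leq A_c(F,Y_i)=A_c(F,Y_{i+1})\leq(1+c)A(F,Y_{i+1})\]
for all $F$. As $c<\lambda(Y_i)$, Lemma \ref{gap} shows that $Y_{i+1}$ is $\ep(n)$-lc. We continue with $b=c$. The process stops by Lemma \ref{term}, Lemma \ref{gap} and Theorem \ref{acc}.
\end{proof}

\begin{rk}
This is the step at which the method can leave the terminal category. Consider the foliation of $\Cc^2$ by the curves $x^2+y^3=\mathrm{const}$, with no boundary. The ordinary blow-up of the origin has $\ell=0$. The maximal extraction is the weighted blow-up with weights $(3,2)$, for which $A=5$ and $\ell=-1$, and the resulting surface is singular.
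\end{rk}

\section{Constructing frames}\label{sfr}
Let $Y$ be a model and let $(y_a,\xi_a)$ be a frame near a closed point $x$. Let $\Gamma_a$ be the reduced sum of the components of $\dv y_a$ which are not in $D$. Choose an affine neighbourhood $V$ of $x$ which meets only those components of $D$ and of the $\Gamma_a$ that pass through $x$. Take a local cover $\pi:\Spec R\rightarrow V$ for these components. Let $e_i\in R$ be the equations of the pull-backs of the components $D_i$ of $D$. Let $z_a$ be the product of the equations for the components of $\Gamma_a$. Put
\[\eta_a=\xi_a/z_a,\qquad\theta_a=z_a\,dy_a/y_a.\]
By (F1) and (F3), $\eta_a$ is a derivation of $R$ which preserves every ideal $(e_i)$. The form $\theta_a$ is an $R$-linear combination of the forms $de_i/e_i$ and $dg$ with $g\in R$. By (F2) the $\theta_a$ are dual to the $\eta_a$.

If $\Gamma_a$ had two components through $x$, then $\theta_a(\eta_a)$ would vanish at $\tilde x$. So either $z_a=1$, or $y_a$ is the product of a non-zero power of $z_a$, a Laurent monomial in the $e_i$ and a unit.

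\begin{pro}\label{frame}
If $Y$ is $(r-1)$-framed and $\ell_r(\cdot,Y)\geq0$, then $Y$ is $r$-framed.
\end{pro}
\begin{proof}
We use the notation above for an $(r-1)$-frame near $x$.

\emph{Step 1. A complementary vector field.}
Let $\Ll$ be the module of derivations of $R$ which lie in $\Frac(R)\otimes\F_r$ and preserve every $(e_i)$. Put
\[\delta=\delta_r-\sum_{a<r}\theta_a(\delta_r)\eta_a=\delta_r-\sum_{a<r}\frac{\delta_ry_a}{y_a}\xi_a.\]
The functions $y_1,\ldots,y_{r-1},f_r,\ldots,f_n$ form a transcendence basis. We have $\delta f_r=f_r$, and $\delta$ kills the other members of this basis. So $\delta$ commutes with the $\xi_a$, and it is regular and nowhere zero over $U$. Let $h=\prod e_i^{-\ord_{D_i}\delta}$ and $\partial=h\delta$. The forms $\theta_a$ take values in $R$ on $\Ll$, and their common kernel is $R\partial$. Hence
\begin{equation}\label{ebasis}
\Ll=R\eta_1\oplus\cdots\oplus R\eta_{r-1}\oplus R\partial.
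\end{equation}

Let $I\subset R$ be the ideal generated by $\partial(R)$ and the elements $\partial e_i/e_i$. Since $f_r$ is a unit times a Laurent monomial in the $e_i$, we have $h=\partial f_r/f_r\in I$. Likewise $\partial y_a=0$ gives $\partial z_a/z_a\in I$. Therefore
\begin{equation}\label{ebr}
[\eta_a,\partial]=\frac{\eta_ah}{h}\,\partial+\frac{\partial z_a}{z_a}\,\eta_a\in R\partial+I\eta_a.
\end{equation}
Together with the identity $\eta_a(\partial e_i/e_i)=\partial(\eta_ae_i/e_i)+[\eta_a,\partial]e_i/e_i$, this shows $\eta_a(I)\subset I$. In the next two steps we prove that $I=R$.

\emph{Step 2. If $\m\supset I$ is a maximal ideal, then $\partial$ is nilpotent on every $R/\m^k$.}
Let $\hat R$ be the completion at $\m$, which is a normal domain. The semisimple parts of $\partial$ on the spaces $R/\m^k$ define a continuous derivation $\sigma$ of $\hat R$. It preserves every $\partial$-stable ideal. An $\hat R$-linear map between such ideals which commutes with $\partial$ also commutes with $\sigma$. Suppose that $\sigma\neq0$.

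Let $g\in\Frac(R)$ satisfy $\partial g=0$. The ideal $J=\{a\in\hat R\mid ga\in\hat R\}$ is $\partial$-stable, and multiplication by $g$ is a map $J\rightarrow\hat R$ which commutes with $\partial$. Hence $\sigma g=0$. This applies to $n-1$ members of our transcendence basis, so $\sigma=u\partial$ for some $u\in\Frac(\hat R)$.

The derivation $\partial$ acts as zero on $\hat R/I\hat R$ and on $e_i\hat R/e_iI\hat R$, and then so does $\sigma$. This gives $uI\hat R\subset I\hat R$, so $u\in\hat R$ by normality. A non-zero semisimple derivation acts non-trivially on $\m/\m^2$. Hence $u$ is a unit.

Let $p_0:\hat R\rightarrow\ker\sigma$ be the projection along the other eigenspaces. It is linear over $\ker\sigma$, it kills the image of $\sigma$, and it sends units to units. Since $\sigma$ acts as zero on $e_i\hat R/e_i\m\hat R$, the element $p_0(e_i)$ generates $e_i\hat R$. So we can write $f_r=f'w$ and $h=h'w'$, where $w,w'$ are units and $\sigma f'=\sigma h'=0$. Then
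\[\sigma(\log w)=\frac{\sigma f_r}{f_r}=uh=h'uw'.\]
Applying $p_0$ gives $0=h'p_0(uw')$. This is impossible, because $h'\neq0$ and $p_0(uw')$ is a unit. Thus $\sigma=0$.

\emph{Step 3. We have $I=R$.}
Otherwise let $\p$ be a minimal prime of $I$. In characteristic zero, a derivation which preserves an ideal preserves its minimal primes \cite{se2}. So $\eta_a(\p)\subset\p$. Since $\partial(R)\subset\p$, the map $\partial$ is $R$-linear on $\p/\p^2$. By Step 2 and the Artin--Rees lemma, it is nilpotent on $\p/\m\p$ for every maximal ideal $\m\supset\p$. Hence it is nilpotent at the generic point of $\Spec R/\p$.

Let $\n$ be the maximal ideal of $R_\p$ and consider the ideals $J_k=\partial^k(\n)+\n^2$. We have $J_0=\n$, $\partial(J_k)\subset J_{k+1}$, and $J_N=\n^2$ for some $N\geq1$. Induction on $k$ and (\ref{ebr}) show that $\eta_a(J_k)\subset J_k$. Take a variable $t$ which is killed by all these derivations, and form the algebra
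\[\mathcal R=R_\p[t,\ t^{-N}J_0,\ t^{-N-1}J_1,\ \ldots,\ t^{-2N+1}J_{N-1}]\subset R_\p[t,t^{-1}].\]
It contains $t^{-1}\n$ and $t^{-2N}J_N$. So it is preserved by $t^{-1}\partial$, as well as by the $\eta_a$. The element $t$ is not a unit of $\mathcal R$. By \cite{se1,se2} the same derivations preserve the normalization of $\mathcal R$, and each minimal prime of $(t)$ in it. The valuation $v$ of such a prime therefore satisfies
\[v(\eta_ag)\geq v(g),\qquad v(\partial g)\geq v(g)+v(t)>v(g)\]
for all non-zero $g\in\Frac(R)$.

The valuation $v$ is divisorial and positive on $\n$. So its restriction to $\Frac(R)$ is a positive multiple of the valuation of a prime divisor $\tilde F$ over $\Spec R$. The inequalities above give
\[\ord_{\tilde F}(\eta_1\wedge\cdots\wedge\eta_{r-1}\wedge\partial)>0.\]
By (\ref{ebasis}) this polyvector field equals $g\Xi_r$ with $\dv g=\pi^*L_r$. Hence the divisor $F$ over $Y$ which lies under $\tilde F$ has $\ell_r(F,Y)<0$. This contradicts the assumption.

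\emph{Step 4. The new frame.}
Since $I=R$, one of the following holds at $\tilde x$.
\begin{enumerate}[(i)]
\item Some $\partial e_i/e_i$ is a unit. We put $z=e_i$.
\item There is an eigenfunction $z\in R$ vanishing at $\tilde x$ such that $\partial z$ is a unit.
\end{enumerate}
Let $k$ be the degree of $\pi$ and put $y_r=z^k\in\Cc(Y)$. Define
\[\xi_r'=\frac{y_r}{\delta y_r}\,\delta=\frac{z}{k\,\partial z}\,\partial,\qquad
\xi_a'=\xi_a-\frac{\xi_ay_r}{y_r}\,\xi_r'=z_a\Big(\eta_a-\frac{\eta_az}{\partial z}\,\partial\Big)\quad(a<r).\]
The first expressions show that these are rational vector fields on $Y$ which lie in $\F_r$ and satisfy (F2). In both cases $z/\partial z$ and $\eta_az/\partial z$ are regular at $\tilde x$. So the second expressions give (F1) near $x$, and (F3) for $a<r$. In case (i) the divisor of $y_r$ is supported in $D$ near $x$. In case (ii) the field $\xi_r'$ is divisible by $z$. Thus (F3) also holds for $a=r$.
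\end{proof}

\begin{defn}
A variety $Y$ is \emph{simplicial} if for every closed point $x$ there are prime divisors $B_1,\ldots,B_k$ on $Y$ with the following property. The analytic germ of $(Y,B_1,\ldots,B_k)$ at $x$ is the product of a smooth germ and the germ at the fixed point of a $k$-dimensional simplicial affine toric variety with its $k$ invariant divisors.
\end{defn}

\begin{lem}\label{simp}
An $n$-framed model is simplicial.
\end{lem}
\begin{proof}
For an $n$-frame, the $\theta_a$ form a basis of the dual of the module of derivations of $R$ tangent to $\pi^*D$. By Nakayama's lemma we can choose another basis at $\tilde x$ of the form
\[dx_1/x_1,\ \ldots,\ dx_j/x_j,\ dx_{j+1},\ \ldots,\ dx_n.\]
Here $x_1,\ldots,x_j$ are among the $e_i$, and the other $x_i$ are eigenfunctions which vanish at $\tilde x$. For $i>j$ write $\dv x_i=\pi^*B_i$.

The form $\bigwedge dx_i/x_i$ descends to $Y$. Its divisor near $x$ is $-B$, where $B=D+\sum_{i>j}B_i$. This form has non-negative logarithmic order along every divisor, so $(Y,B)$ is lc near $x$. In particular $B$ is reduced. It has at least $n$ components through $x$, and they are $\Q$-Cartier. An lc pair of dimension $n$ with this property is locally the quotient of a simple normal crossing pair by a finite abelian group which preserves each of the $n$ components (\cite[Proposition 34]{dfkx}; see also \cite[18.22]{k92}).
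\end{proof}

\section{Factorizing birational maps}\label{sfac}
\subsection{Resolving simplicial varieties}
\begin{pro}\label{toric}
Let $Y$ be a terminal simplicial projective variety. There is a sequence of divisorial contractions of terminal varieties $Y_m\rightarrow\cdots\rightarrow Y_0=Y$ with $Y_m$ smooth.
\end{pro}
\begin{proof}
Describe the toric germ at $x$ by the cone $\R^k_{\geq0}$ and a lattice $N\supset\Z^k$ in which the standard basis vectors $u_i$ are primitive. The index $i(x)=[N:\Z^k]$ is the order of the local fundamental group. It is upper semicontinuous, and it equals one exactly at smooth points.

If the center of a divisor $F$ contains $x$, then $w(F)=(v_F(B_1),\ldots,v_F(B_k))$ lies in $N$. Write $|w|$ for the sum of the coordinates. Then $A(F,Y)\geq|w(F)|$, with equality exactly when $F$ is the toroidal divisor attached to $w(F)$. Call $F$ \emph{fractional} if $v_F$ takes a non-integral value on some Weil divisor of $Y$. The $B_i$ generate the local class group, so this is equivalent to $w(F)\notin\Z^k$.

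Assume that $Y$ is singular. Choose a fractional divisor $E$ with $A(E,Y)$ minimal. This is possible because log discrepancies over $Y$ have bounded denominators. Let $x$ be any closed point of its center and put $w=w(E)$. The primitive vector $w'$ on the ray through the fractional part of $w$ defines a fractional divisor. So
\[A(E,Y)\leq|w'|\leq|w|\leq A(E,Y).\]
Hence $E$ is toroidal at $x$ and $0\leq w_i<1$ for all $i$.

It follows that the graded algebra of valuation ideals of $E$ is finitely generated. Its $\mathrm{Proj}$ is a projective variety $Y'$, given over each such $x$ by the star subdivision at $w$. So $Y'$ is simplicial, in particular $\Q$-factorial, and $Y'\rightarrow Y$ is a divisorial contraction. The new maximal cones are obtained by replacing some $u_i$ with $w_i>0$ by $w$. Such a cone has index $w_i\,i(x)<i(x)$.

We check that $Y'$ is terminal. If not, one of these cones contains a primitive vector
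\[u=\alpha w+\sum_{j\neq i}\beta_ju_j,\qquad\alpha+\sum_{j\neq i}\beta_j\leq1,\]
which is not one of its generators. Then $\alpha<1$, and $\alpha>0$ because $Y$ is terminal. The $i$-th coordinate $\alpha w_i$ of $u$ is not an integer. Since $|w|>1$, we also have $|u|\leq\alpha|w|+1-\alpha<|w|$. This contradicts the choice of $E$.

Now repeat the construction, and suppose that it never stops. At each step record the largest index on the center. These numbers are bounded. Let $d\geq2$ be the largest one which occurs infinitely often, and discard the steps up to the last occurrence of a larger one. At each remaining step the closed set $\{i\geq d\}$ maps isomorphically onto a closed subset of its predecessor. This subset is proper whenever $d$ is recorded, which contradicts the Noetherian property.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{rthm}]
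Choose $U$ and $f_1,\ldots,f_n$ as in Convention \ref{flag}. Proposition \ref{terminal} leads from $X$ to a terminal $0$-framed model. Suppose that we have reached a terminal $(r-1)$-framed model. Propositions \ref{round} and \ref{frame} lead to an $r$-framed $\ep(n)$-lc model, and Proposition \ref{terminal} then leads to a terminal $r$-framed model. After $n$ rounds we have a terminal $n$-framed model. It is simplicial by Lemma \ref{simp}, and Proposition \ref{toric} resolves it. Every step is a divisorial contraction between $\Q$-factorial $\ep$-lc varieties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
Let $\tilde X\rightarrow X$ and $\tilde X'\rightarrow X'$ be the resolutions of Theorem \ref{rthm}. By \cite[Theorem 0.1.1]{akmw}, the map $\tilde X\dashrightarrow\tilde X'$ is a composition of blow-ups and blow-downs of smooth projective varieties along smooth irreducible centers, and each of these varieties has a morphism to $\tilde X$ or to $\tilde X'$. Every non-trivial blow-up of this kind is a divisorial contraction. Joining the three sequences proves the theorem, including the statement over $S$.
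\end{proof}

\end{document}
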